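\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\d{\partial}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\ord{\operatorname{ord}}
\def\aut{\operatorname{aut}}
\def\ini{\operatorname{in}}

\begin{document}

\title{Symmetries and 2-jet determination for hypersurfaces of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth local CR automorphisms of a smooth real hypersurface of finite D'Angelo type in $\C^{n+1}$ are determined by their 2-jets. Neither pseudoconvexity nor any condition on a polynomial model is assumed. Their 1-jets suffice unless the hypersurface is formally equivalent to a balanced model. We also describe the graded symmetry algebra of every holomorphically nondegenerate pseudoconvex model, and answer a question of Bertrand, Kol\'a\v r and Meylan.
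\end{abstract}

\maketitle

\section{Introduction}

By the work of Cartan, Tanaka, and Chern and Moser \cite{CM}, a local automorphism of a Levi nondegenerate hypersurface is determined by its 2-jet at a point. More precisely, it is determined by its 1-jet and one further real number. Beloshapka \cite{Be} and Loboda \cite{Lo} showed that, for real-analytic hypersurfaces, this number is needed only on hyperquadrics. It is a long-standing problem to decide how much of this survives when the Levi form degenerates; see the survey \cite{LM22}.

In $\C^2$, Ebenfelt, Lamel and Zaitsev \cite{ELZ} proved 2-jet determination for real-analytic hypersurfaces of finite type. Kol\'a\v r \cite{K05,K06} showed that 1-jets suffice except on $\Im w=|z|^{2k}$. In higher dimension, Lamel and Mir \cite{LM07} proved that at a point of finite D'Angelo type \cite{DA} some finite jet, of order depending on the hypersurface, determines the Taylor series of a CR map. For smooth hypersurfaces, determination of the map itself was obtained under additional nondegeneracy conditions by Ebenfelt \cite{E} and by Bertrand, Della Sala and Lamel \cite{BDL}.

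Explicit jet orders have come from polynomial models. Give $z_j$ a rational weight $0<\mu_j\le\frac12$ and give $w$ weight one. A \emph{model} is a hypersurface
\begin{equation}\label{model}
M_P=\{(z,w)\in\C^n\times\C:\ \Im w=P(z,\bar z)\},
\end{equation}
where $P\neq0$ is a real polynomial, weighted homogeneous of degree one, without pluriharmonic terms. We call it \emph{balanced} if each monomial of $P$ has weight $\frac12$ in $z$ and weight $\frac12$ in $\bar z$. A hypersurface \emph{has model} $M_P$ if it is given by $\Im w=P+(\text{terms of weight}>1)$. Every hypersurface of finite Catlin multitype \cite{C84} has a model. Kol\'a\v r, Meylan and Zaitsev \cite{KMZ} described the graded Lie algebra $\g=\aut(M_P,0)$ of a holomorphically nondegenerate model. It may contain nonlinear rigid fields, and then 2-jets need not suffice.

Kim and Kol\'a\v r \cite{KK} studied the effect of pseudoconvexity. Their preprint states that for a holomorphically nondegenerate pseudoconvex model the only positive weights in $\g$ are $\frac12$ and $1$, and deduces 2-jet determination. The argument uses an embedding of $\g$ into the symmetry algebra of the sphere which is not justified there. Bertrand, Kol\'a\v r and Meylan \cite{BKM} credit \cite{KK} with the case $\g_1\ne0$, which includes sums of squares. They exclude real rotations, obtain partial results in $\C^3$, and ask whether 2-jet determination holds for all pseudoconvex hypersurfaces with holomorphically nondegenerate model.

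Our main result requires neither pseudoconvexity nor a nondegenerate model. Throughout, smooth means $C^\infty$, and the coordinates are chosen so that $0\in M$ and $T_0M=\{\Im w=0\}$. An \emph{automorphism} is a germ of a smooth CR diffeomorphism of $(M,0)$; this includes the germs of biholomorphisms preserving $(M,0)$. Its Taylor series is a formal holomorphic map, whose last component we denote by $G$.

\begin{Thm}\label{T1}
Let $M\subset\C^{n+1}$ be a smooth real hypersurface of finite D'Angelo type at $0$. If an automorphism $F$ is tangent to the identity at $0$ and $G_{ww}(0)=0$, then $F$ is the identity. In particular, automorphisms are determined by their 2-jets at $0$.
\end{Thm}

We can also say where the second derivative is needed.

\begin{Thm}\label{T2}
Let $M$ be as in Theorem \ref{T1}. Its automorphisms are determined by their 1-jets unless $(M,0)$ is formally equivalent to a balanced model. If $M$ is real-analytic, 1-jet determination fails if and only if $(M,0)$ is biholomorphic to a balanced model.
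\end{Thm}

For merely smooth $M$ we do not know whether the formal equivalence can be replaced by a CR equivalence.

\begin{Cor}\label{Cor}
Local automorphisms of a compact real-analytic hypersurface in $\C^{n+1}$ are determined by their 2-jets at any point. If $\Omega$ is a smoothly bounded pseudoconvex domain of finite type, $p\in\d\Omega$, and $F\in\operatorname{Aut}(\Omega)$ satisfies $F(Z)=Z+o(|Z-p|^2)$, then $F$ is the identity.
\end{Cor}

A nondegenerate pseudoconvex model may contain complex curves, so Theorem \ref{T1} does not cover the setting of \cite{KK}. The next two theorems prove the statements of \cite{KK} in a sharper form and answer the question of \cite{BKM}. Let $E$ be the Euler field, and let $\kappa$ be the number of weights $\mu_j$ equal to $\frac12$.

\begin{Thm}\label{T3}
Let $M_P$ be pseudoconvex and holomorphically nondegenerate. Then $\dim\g_{-1}=1$, $\dim\g_{-1/2}=2\kappa$, and $\g_0=\R E\oplus\mathfrak k$, with $\mathfrak k$ isomorphic to a subalgebra of $\mathfrak u(n)$. If $P$ is balanced, then
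$$\g=\g_{-1}\oplus\g_{-1/2}\oplus\g_0\oplus\g_{1/2}\oplus\g_1,\qquad \dim\g_{1/2}=2\kappa,\quad\dim\g_1=1.$$
If $P$ is not balanced, then
$$\g=\g_{-1}\oplus\bigoplus_{m\ \mathrm{even}}\g_{-1/m}\oplus\g_0 .$$
\end{Thm}

\begin{Thm}\label{T4}
Let $M$ be a smooth pseudoconvex hypersurface with a holomorphically nondegenerate model $M_P$. Then the conclusion of Theorem \ref{T1} holds. If $P$ is not balanced, automorphisms are determined by their 1-jets.
\end{Thm}

Finite type cannot be weakened to minimality and holomorphic nondegeneracy in Theorem \ref{T1}, even for pseudoconvex hypersurfaces (Example \ref{Ex}).

Section 2 fixes notation. Section 3 treats rigid symmetries of pseudoconvex models, by means of Liouville's theorem. Section 4 classifies nilpotent symmetries, and Section 5 shows that they force a finite type hypersurface to be a balanced model. Section 6 passes from Taylor series to smooth maps. The main results are proved in Section 7.

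\section{Preliminaries}

We write $R=\C[[z]]$, and $\m$ for the maximal ideal of a power series ring. A bar on a series conjugates its coefficients. In formal normal coordinates \cite[Ch.~IV]{BER99}, $M$ is given by
$$\bar w=\Theta(\bar z,z,w),\qquad \Theta(0,z,w)=\Theta(\chi,0,w)=w .$$
Any transversal formal complex curve, with a parameter that is real on $M$, can be made the $w$-axis of such coordinates: straighten the curve and replace $w$ by $\Theta(0,z,w)$. Put
$$\phi(z,\chi)=\Theta(\chi,z,0)=\sum_{|\alpha|\ge1}q_\alpha(z)\chi^\alpha .$$
If $M$ has finite D'Angelo type, then
\begin{equation}\label{ft}
\phi(\gamma(s'),\bar\gamma(s))\not\equiv0\quad\text{for every nonzero formal curve }\gamma\in(s\C[[s]])^n .
\end{equation}
Otherwise the truncations of $(\gamma,0)$ would have arbitrarily high contact with $M$. In particular, the $q_\alpha$ generate an $\m$-primary ideal.

A \emph{symmetry} is a formal holomorphic field $X=f\cdot\d_z+g\,\d_w$ such that $X+\bar X$ is tangent to $M$. This means that
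\begin{equation}\label{tan}
X\Theta=\bar g(\chi,\Theta)-\Theta_\chi\cdot\bar f(\chi,\Theta).
\end{equation}
Setting $\chi=0$ gives
\begin{equation}\label{g}
g(z,w)=\bar g(0,w)-\Theta_\chi(0,z,w)\cdot\bar f(0,w).
\end{equation}
If $X(0)=0$, then $g(z,0)=0$, and the field $Y=f(z,0)\cdot\d_z$ satisfies
\begin{equation}\label{Y}
Y\phi=\bar g(\chi,\phi)-\phi_\chi\cdot\bar f(\chi,\phi).
\end{equation}
We call $X$ \emph{nilpotent} if $X(0)=0$, $f_w(0)=0$, $g_w(0)=0$ and the matrix $f_z(0)$ is nilpotent.

A formal automorphism $F$ tangent to the identity has a formal logarithm $X$, which vanishes to second order and has the same quadratic part as $F$. The Taylor coefficients of $\exp\sigma X$ are polynomials in $\sigma$. This map preserves $M$ for $\sigma\in\mathbb Z$, hence for $\sigma\in\R$. So $\log F$ is a nilpotent symmetry.

We use three algebraic facts.
\begin{itemize}
\item[(A)] A formal vector field that kills generators of an $\m$-primary ideal is zero. Indeed, the whole ring is finite over the ring of power series in these generators.
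\item[(B)] If $D$ is a locally nilpotent derivation of a domain over $\C$, then $\deg_Dp=\max\{j:D^jp\ne0\}$ is additive on products. Hence $Dp=ap$ and $p\neq0$ imply $a=0$.
\item[(C)] In a Noetherian $\C$-algebra, the minimal primes of an ideal stable under a derivation are stable \cite{Se}.
\end{itemize}

\begin{Lem}\label{lnd}
If $X$ is a nilpotent symmetry, then $Y$ is a locally nilpotent derivation of the algebra generated by the $q_\alpha$.
\end{Lem}

\begin{proof}
We have $\phi=O(|\chi|)$. Hence $\bar g(\chi,\phi)=\phi\cdot O(|\chi|)$ and $\bar f(\chi,\phi)=\overline{f_z(0)}\chi+O(|\chi|^2)$. Compare coefficients of $\chi^\alpha$ in \eqref{Y}. Then $Yq_\alpha$ is given by a nilpotent linear map of the $q_\beta$ with $|\beta|=|\alpha|$, plus a polynomial in the $q_\beta$ with $|\beta|<|\alpha|$. Such a triangular derivation is locally nilpotent.
\end{proof}

For a model \eqref{model} we have $\Theta=w-2iP(z,\chi)$. We put
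$$\rho=P-\Im w,\qquad W=\d_w,\qquad E_0=\sum\mu_jz_j\d_{z_j},\qquad E=w\d_w+E_0 .$$
Thus $P$ is balanced if and only if $2E_0P=P$. The homogeneous components of a symmetry are polynomial symmetries, and $\g_c$ denotes those of weight $c$. A symmetry is \emph{rigid} if its coefficients do not depend on $w$.

Let $\mathcal L$ be the linear span of the $q_\alpha$. It has a basis $\ell=(\ell_1,\dots,\ell_d)$ such that $P=\sum\eps_k|\ell_k|^2$ with $\eps_k=\pm1$. The model is holomorphically nondegenerate if and only if $d\ell$ has generic rank $n$. Equivalently, no nonzero holomorphic field $f\cdot\d_z$ kills $P$. The model is pseudoconvex if and only if $P$ is plurisubharmonic.

\section{Rigid symmetries of pseudoconvex models}

In this section $M_P$ is pseudoconvex and holomorphically nondegenerate. A field $T=Y+g(z)\d_w$, with $Y=f(z)\cdot\d_z$, is a symmetry if and only if $(T+\bar T)\rho=0$, that is,
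\begin{equation}\label{rig}
(Y+\bar Y)P=\Im g .
\end{equation}
If $Y=0$, then $T\in\R W$. The terms of \eqref{rig} free of $\bar z$ show that $g\in\mathcal L\oplus\C$. The coefficients of $\bar z^\alpha$, $\alpha\ne0$, then show that $Y$ preserves $\mathcal L\oplus\C$. If $T$ is homogeneous of nonzero weight, $Y$ is nilpotent on this space.

\begin{Lem}\label{liou}
Let $T$ be a homogeneous rigid symmetry such that $Y\ne0$ and $Y$ is nilpotent on $\mathcal L\oplus\C$. Put $D=i(T-\bar T)$. Then $T$ has weight $-1/m$ for an even integer $m>0$, $Y(0)\ne0$, and $D^m\rho$ is a nonzero constant. In particular, there are no nonzero rigid symmetries of positive weight.
\end{Lem}

\begin{proof}
For $\zeta=x+iy$ consider the polynomial
$$U=e^{\zeta T+\bar\zeta\bar T}\rho=\sum\eps_k|e^{\zeta Y}\ell_k|^2-\Im(e^{\zeta T}w).$$
We claim that it is plurisubharmonic in $(\zeta,z)$. Let $\mathcal Z$ be the Zariski closure of $\ell(\C^n)$. The form $\sum\eps_k|dx_k|^2$ is semipositive on $T\mathcal Z$ at the points $\ell(z)$ with $z$ generic. By density it is semipositive at all regular points of $\mathcal Z$. The polynomial map $(\zeta,z)\mapsto e^{\zeta Y}\ell(z)$ takes values in $\mathcal Z$ for small $\zeta$, hence for all $\zeta$, and its generic value is a regular point. This proves the claim.

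Since $(T+\bar T)\rho=0$, we have $U=e^{yD}\rho=\rho+\sum_{j=1}^mu_j(z,\bar z)y^j$, where $m$ is the degree of $U$ in $y$. Suppose $m\le1$. Then $U_{\zeta\bar\zeta}=0$, so the mixed entries of the Levi form vanish and $D\rho=2iYP-g$ is constant. As $YP$ has no purely holomorphic terms, $YP=0$. This contradicts nondegeneracy.

So $m\ge2$. Put $u=u_m$. The function $uy^m=\lim_{r\to\infty}r^{-m}U(r\zeta,z,w)$ is plurisubharmonic. Hence $m$ is even and $u\ge0$ is plurisubharmonic. At $y=1$, the $2\times2$ minors of the Levi form give
$$u\ \d\bar\d u(\xi,\bar\xi)\ge\tfrac m{m-1}|\d u(\xi)|^2\qquad(\xi\in\C^n).$$
It follows that $-(1+u)^{-1/(m-1)}$ is plurisubharmonic on $\C^n$. It is bounded above, so it is constant. Thus $D^m\rho=m!\,u$ is a nonzero constant. If $T$ has weight $c$, then $D^m\rho$ has weight $1+mc$, so $c=-1/m$. Finally $T(0)\ne0$ and $g(0)=0$, so $Y(0)\neq0$.
\end{proof}

\begin{Lem}\label{rot}
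Let $\mathfrak k$ be the algebra of rigid symmetries of weight zero. Its elements act on polynomials semisimply with imaginary eigenvalues, and $\mathfrak k$ embeds in $\mathfrak u(n)$.
\end{Lem}

\begin{proof}
Here $g=0$, because $\mathcal L$ has no elements of weight one. So $\mathfrak k$ is the Lie algebra of the real linear algebraic group $K$ of weight preserving polynomial automorphisms of $\C^n$ that fix $P$. It therefore contains the nilpotent and hyperbolic Jordan parts of its elements. The nilpotent parts vanish by Lemma \ref{liou}.

Let $Y\in\mathfrak k$ be semisimple with real eigenvalues. The function $\zeta\mapsto P(e^{\zeta Y}z)$ is subharmonic, independent of $\Re\zeta$, and bounded on the imaginary axis. It is therefore constant, so $YP=0$ and $Y=0$. Thus $K$ has no nontrivial unipotent subgroups or split tori. It is compact, and so acts faithfully on $T_0\C^n$.
\end{proof}

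\begin{Lem}\label{int}
Let $X$ be a homogeneous symmetry such that $T=[W,X]$ is a nonzero rigid field of weight $-1/m$, $m\geq2$. Then $m=2$.
\end{Lem}

\begin{proof}
Suppose $m>2$. The symmetry $[T,X]$ commutes with $W$ and has weight $1-2/m>0$. So it vanishes, and $X+\bar X$ commutes with $D=i(T-\bar T)$. Since $X-wT$ is independent of $w$, so is $(X+\bar X)\rho-(\Im w)D\rho$. Tangency now gives
$$(X+\bar X)\rho=-\rho\,D\rho .$$
The derivation $D$ has negative weight, so it is locally nilpotent on polynomials, and $\deg_D\rho=m$ by Lemma \ref{liou}. The left side has $\deg_D\le m$ and the right side has $\deg_D=2m-1$, a contradiction.
\end{proof}

\section{Nilpotent symmetries}

We first show that, in the finite type case, a nilpotent symmetry vanishes on the Segre variety $\{w=0\}$. Otherwise its long orbits would degenerate to a complex curve in $M$.

\begin{Pro}\label{segre}
If $M$ satisfies \eqref{ft}, every nilpotent symmetry is divisible by $w$.
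\end{Pro}

\begin{proof}
Suppose that $Y=f(z,0)\cdot\d_z\ne0$. Consider the subrings of $R$ consisting of the power series in the $q_\alpha$ with $|\alpha|\le k$. For large $k$, $R$ is a finite module over such a ring. So this increasing chain stabilizes at a ring $R_0$, which contains all the $q_\alpha$ and over which $R$ is finite. By Lemma \ref{lnd}, $R_0$ is $Y$-stable and is topologically generated by finitely many $x_i\in\m$, each killed by a power of $Y$. By (A), $Y$ does not kill all the $x_i$. Hence
$$c=\min\{\ord(Y^jx_i)/j:\ j\ge1,\ Y^jx_i\ne0\}$$
is a positive rational number, say $c=r/e$. By the chain rule, $\ord Y^jh\ge cj$ for all $h\in R_0$ and $j\geq0$. For a generic $y\in\C^n$ define a ring homomorphism
$$\Psi:R_0\to\C[[t,\sigma]],\qquad\Psi(h)=\sum_{j\ge0}\frac{\sigma^j}{j!}\,t^{-rj}\,(Y^jh)(t^ey).$$
It satisfies
\begin{equation}\label{psi}
\Psi(Yh)=t^r\d_\sigma\Psi(h),\qquad \Psi(h)|_{t=\sigma=0}=h(0).
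\end{equation}
Let $\mathfrak q$ be the kernel of $h\mapsto\Psi(h)|_{t=0}$. It is a prime ideal. It contains $Y(R_0)$ by \eqref{psi}. It is not maximal, because the minimum defining $c$ is attained.

Let $\mathfrak p\subset R$ be a prime lying over $\mathfrak q$. It is not maximal, and it is minimal over the $Y$-stable ideal $\mathfrak qR$. By (C), $Y$ induces a derivation of $R/\mathfrak p$. This derivation vanishes on $R_0/\mathfrak q$, over which $R/\mathfrak p$ is finite, so it is zero. Choose a nonzero formal curve $\gamma(s)$ on which $\mathfrak p$ vanishes. Then $f(\gamma(s),0)=0$.

Substitute $\chi=\bar\gamma(s)$ in \eqref{Y}, and write $\phi_\gamma=\phi(z,\bar\gamma(s))\in R_0[[s]]$. Since $\bar f(\bar\gamma,0)=0$ and $\bar g(\bar\gamma,0)=0$, we get
$$Y\phi_\gamma=a\,\phi_\gamma,\qquad a\in R_0[[s]].$$
Apply $\Psi$ to the coefficients. The series $\Phi=\Psi(\phi_\gamma)\in\C[[t,\sigma,s]]$ satisfies $t^r\d_\sigma\Phi=\Psi(a)\Phi$.

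Suppose that $\Phi_0=\Phi|_{t=0}$ is nonzero. Then $t^r$ divides $\Psi(a)$, so $\d_\sigma\Phi_0=A\Phi_0$ for some $A\in\C[[\sigma,s]]$. But $\Phi_0|_{\sigma=0}=\phi(0,\bar\gamma(s))=0$, and this linear equation forces $\Phi_0=0$.

Thus $\Phi_0=0$, which means that all coefficients of $\phi_\gamma$ lie in $\mathfrak q\subset\mathfrak p$. So $\phi(\gamma(s'),\bar\gamma(s))\equiv0$, contrary to \eqref{ft}.
\end{proof}

\begin{Lem}\label{gauss}
Assume that the $q_\alpha$ generate an $\m$-primary ideal $I$. Let $T\ne0$ be a formal vector field in $z$ with $T\phi=\beta\phi$, where $\beta\in R[[\chi]]$. Then $\beta(z,0)\not\equiv0$, and $\beta(0,\chi)$ is constant.
\end{Lem}

\begin{proof}
Choose linear combinations $h_1,\dots,h_n$ of the $q_\alpha$ such that $I$ is integral over $(h_1,\dots,h_n)$ \cite{NR}. Let $\Bbbk$ be the algebraic closure of $\C(x_1,\dots,x_n)$. By Puiseux's theorem, the substitution $h_i\mapsto sx_i$ extends from $\C[[h]]$ to an embedding $\iota:R\to\Bbbk[[s^{1/e}]]$. The valuation $\nu=\ord_s\circ\,\iota$ is positive on $\m$ and at least $1$ on $I$. Extend the $\d_{x_i}$ to $\Bbbk$. Then
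$$\iota(Tr)=s^{-1}\sum_i\iota(Th_i)\,\d_{x_i}\iota(r)\qquad(r\in R),$$
because both sides are derivations and they agree on $\C[[h]]$. Let $T_0=\sum v_i\d_{x_i}$, $v_i\in\Bbbk$, be the lowest coefficient in $s$ of the operator on the right. It is nonzero by (A).

Write $\iota\phi=sQ+\cdots$ with $Q\in\Bbbk[[\chi]]$. The coefficients of $Q$ span a space containing $x_1,\dots,x_n$, so $T_0Q\ne0$. Hence the lowest coefficient $B\in\Bbbk[[\chi]]$ of $\iota\beta$ is nonzero and satisfies
$$T_0Q=BQ .$$
Each space $R/\{\nu>t\}$ is finite dimensional, so $Q$ and $B$ lie in $\Bbbk\otimes_\C\C[[\chi]]$.

Let $v$ be any valuation of the fraction field of $\C[[\chi]]$ that is trivial on $\C$. Extend it to the tensor product by setting $v(\sum b_j\otimes r_j)=\min v(r_j)$ whenever the $b_j$ are linearly independent over $\C$. This is again a valuation, because a tensor product of fields over $\C$ is a domain. Since $T_0$ acts only on the first factor, $v(T_0Q)\ge v(Q)$. Thus $v(B)\ge0$ for every $v$. A nonconstant series has negative value for some $v$, so $B$ is independent of $\chi$.

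Therefore the coefficient of $\chi^0$ in $\beta$ is nonzero, and all other coefficients have strictly larger $\nu$. In particular they lie in $\m$.
\end{proof}

Let $X\ne0$ be a symmetry divisible by $w$. Write $X=w^kX'$, where $X'=f'\cdot\d_z+g'\d_w$ is not divisible by $w$. If $\phi\neq0$, then $w$ does not divide $\Theta$. So \eqref{tan} gives a series $B(z,w,\chi)$ with
\begin{equation}\label{B}
X'\Theta=\Theta^kB,\qquad \bar g'(\chi,\Theta)-\Theta_\chi\cdot\bar f'(\chi,\Theta)=w^kB .
\end{equation}

\begin{Pro}\label{main}
Let $M$ satisfy \eqref{ft}, and let $X\ne0$ be a nilpotent symmetry. Then $X=wX'$, $X'\Theta=B\Theta$ and $g=w^2B(z,w,0)$, where $B(0,0,\chi)$ is a nonzero real constant.
\end{Pro}

\begin{proof}
By Proposition \ref{segre} we have \eqref{B}. Setting $\chi=0$ gives $g'=w^kB(z,w,0)$. Hence $T=f'(z,0)\cdot\d_z$ is nonzero, and
$$T\phi=\beta\phi,\qquad\beta=\phi^{k-1}B(z,0,\chi).$$
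By Lemma \ref{gauss}, $\beta(z,0)\not\equiv0$, so $k=1$. Setting $z=0$ in the second equation of \eqref{B} gives $\bar g'(\chi,w)=wB(0,w,\chi)$. Comparing the two formulas for $g'$, we find $\beta(0,\chi)=\bar\beta(\chi,0)$. The left side is constant by Lemma \ref{gauss}, and the right side is nonzero. At $\chi=0$ the identity shows that the constant is real.
\end{proof}

\begin{Pro}\label{nilmodel}
Let $M_P$ be pseudoconvex and holomorphically nondegenerate, and let $X\neq0$ be a homogeneous nilpotent symmetry. Then $P$ is balanced and $X$ is a real multiple of $X_1=w(w\d_w+2E_0)$. Conversely, $X_1$ is a symmetry of every balanced model.
\end{Pro}

\begin{proof}
By \eqref{Y}, $(Y+\bar Y)P=aP$ with $a\in\C[\mathcal L]\otimes\C[\chi]$. Since $a$ is real, it lies in $\C[\mathcal L]\otimes\C[\bar{\mathcal L}]$. On this domain $Y+\bar Y$ is locally nilpotent, by Lemma \ref{lnd}. So $a=0$ by (B). Thus $Y$ is a rigid symmetry, is nilpotent on $\mathcal L\oplus\C$, and vanishes at $0$. Lemma \ref{liou} gives $Y=0$.

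So \eqref{B} holds, with $B$ a polynomial. By nondegeneracy, $X'\Theta=g'-2if'\cdot P_z$ is nonzero. Its degree in $\chi$ is at most that of $\Theta$. Hence $k=1$ and $B=B(z,w)$. Conjugating the first equation of \eqref{B} and comparing with the second, we get
$$B(z,w)=\bar B(\chi,w-2iP).$$
Putting $z=0$ shows that $B$ depends only on $w$, and then that it is a real constant. Normalize $B=1$. Then $g'=w$, and $Y'=f'\cdot\d_z$ satisfies $Y'P=P$. By nondegeneracy this equation determines $Y'$, so $Y'$ is independent of $w$ and has weight zero.

Both $iY'$ and $Y'-2E_0$ lie in $\mathfrak k$. By Lemma \ref{rot}, $Y'$ has real eigenvalues. It commutes with $E_0$, so $Y'-2E_0$ also has real eigenvalues. By the same lemma it is zero. The converse follows directly from \eqref{tan}.
\end{proof}

\section{Balanced models}

\begin{Pro}\label{bal}
If $M$ satisfies \eqref{ft} and has a nonzero nilpotent symmetry $X$, then $M$ is formally equivalent to a balanced model.
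\end{Pro}

\begin{proof}
Scale $X$ so that $B(0,0,\chi)=1$ in Proposition \ref{main}.

\emph{Step 1.} Let $V$ be the product of $X'$ with a unit equal to $1$ at the origin. We show that $V$ is formally linearizable and diagonal, with eigenvalues that are reciprocals of positive integers.

Let $\mathfrak a\subset\C[[z,w]]$ be the $\m$-primary ideal generated by the $\chi$-coefficients of $\Theta$. Then $V\mathfrak a\subset\mathfrak a$, so $V(0)=0$, and $(V-1)\mathfrak a\subset\m\mathfrak a$. Take the Poincar\'e--Dulac decomposition $V=V_s+V_n$, in coordinates in which $V_s$ is linear and diagonal. Both parts preserve $\mathfrak a$, and they act on $\mathfrak a/\m\mathfrak a$ as $1$ and $0$. So $\mathfrak a$ is generated by eigenfunctions of $V_s$ with eigenvalue $1$.

As $\mathfrak a$ is $\m$-primary, a pure power of each coordinate occurs in one of these generators. This gives the statement about eigenvalues. The eigenvalues on $\m\mathfrak a$ therefore exceed $1$, so $V_n$ kills the generators. By (A), $V_n=0$.

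\emph{Step 2.} Linearize $X'$, taking as last coordinate an eigenfunction that generates the invariant ideal $(w)$. The corresponding axis $\Gamma$ is transversal to $M$ and invariant under $X$. In a parameter that is real on $\Gamma\cap M$, the restriction of $X$ to $\Gamma$ has real coefficients. After a real reparametrization it equals $wb(w)\d_w$, with $b(w)=w+\beta w^2$ and $\beta\in\R$.

Take normal coordinates with axis $\Gamma$. Then $f(0,w)=0$, so $g=wb(w)$ by \eqref{g}. Apply Step 1 to $V=X/b(w)$. We have $Vw=w$, and the ideal $(z_1,\dots,z_n)$ is invariant. Replace the $z_j$ by eigenfunctions generating this ideal. The coordinates remain normal, and
$$V=w\d_w+\Lambda_z,\qquad\Lambda_z=\sum\lambda_jz_j\d_{z_j},\qquad 1/\lambda_j\in\mathbb N .$$
Equation \eqref{tan} becomes
\begin{equation}\label{pde}
b(w)(w\Theta_w+\Lambda_z\Theta)=b(\Theta)(\Theta-\Lambda_\chi\Theta).
\end{equation}
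Say that a monomial has bidegree $(p,q)$ if its eigenvalues for $\Lambda_z$ and $\Lambda_\chi$ are $p$ and $q$. At $w=0$, \eqref{pde} gives $\Lambda_\chi\phi=\phi$. By Proposition \ref{main}, $\Lambda_z\phi=(1+O(|z|))\phi$. Hence $\phi=-2iP+\cdots$, where $P\ne0$ has bidegree $(1,1)$ and the other terms have bidegrees $(p,1)$ with $p>1$.

\emph{Step 3.} Give $z_j$ and $\chi_j$ the weight $\mu_j=\lambda_j/2$, give $w$ weight one, and put $\tau=w-2iP$. By normality, all terms of $\Theta-\tau$ have weight greater than $1$. We claim that $\Theta=\tau$ and $\beta=0$.

If not, let $\omega>1$ be the least number such that either the weight $\omega$ part $\delta$ of $\Theta$ is nonzero, or $\omega=2$ and $\beta\ne0$. Put $\beta'=\beta$ if $\omega=2$, and $\beta'=0$ otherwise. The terms of weight $\omega+1$ in \eqref{pde} give
\begin{equation}\label{lin}
w(w\d_w+\Lambda_z+\Lambda_\chi-2)\delta=-2iP\,\big[(1-\Lambda_\chi)\delta+\beta'w\tau\big].
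\end{equation}
Write $\delta=\sum w^j\delta_j(z,\chi)$. The bidegrees in $\delta_j$ satisfy $p,q>0$ and $p+q=2(\omega-j)$, so $j<\omega$. Also $\Lambda_\chi\delta_0=\delta_0$. The left side of \eqref{lin} equals $\sum(2\omega-j-2)w^{j+1}\delta_j$.

Suppose $\omega\ne2$. The top index $j$ must satisfy $j=2\omega-2$, so $j=1$ and $\omega=\frac32$. The coefficient of $w$ gives $\delta_0=-2iP(1-\Lambda_\chi)\delta_1$. In $\delta_1\neq0$ we have $0<q<1$. So the right side is nonzero and all its terms have $q>1$. This contradicts $\Lambda_\chi\delta_0=\delta_0$.

Suppose $\omega=2$. Then \eqref{lin} gives $\delta_1=-2i\beta P$ and $\delta_0=-2\beta P^2$. Since $P^2$ has $q=2$, we get $\beta=0$ and $\delta=0$, again a contradiction.

So $\Theta=w-2iP$. The reality of $M$ implies that $P(z,\bar z)$ is real, and $P$ is balanced.
\end{proof}

\section{Flat automorphisms}

In this section we prove the following.

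\begin{Thm}\label{flat}
Let $M$ be smooth. Assume that it has finite D'Angelo type at $0$, or has a holomorphically nondegenerate model. An automorphism whose Taylor series at $0$ is the identity is itself the identity.
\end{Thm}

We first find a conical region in which $M$ is asymptotic to a nondegenerate hypersurface. The usual model may be degenerate, as it is for $\Im w=|z_1^2-z_2^3|^2+|z_2|^8$. We therefore carry out a lexicographic minimization of weights, in the spirit of \cite{C84}, after a Veronese embedding.

\begin{Pro}\label{scale}
Under the hypotheses of Theorem \ref{flat} there are holomorphic coordinates, positive integers $k_1,\dots,k_n,m$, a polynomial map $h:\C^n\to\C^n$, an open set $U\subset\C^n$, and a holomorphic map $\Phi:\{|s|<s_0\}\times U\to\C^n$ with the following properties.
\begin{enumerate}
\item $\Phi(0,\xi)=0$ and $h_j(\Phi(s,\xi))=s^{k_j}\xi_j$.
\item For $0<s<s_0$ and $|\Re\omega|<1$, the preimage of $M$ under $\Pi_s(\xi,\omega)=(\Phi(s,\xi),s^m\omega)$ is a graph $M_s=\{\Im\omega=P_s(\xi,\bar\xi,\Re\omega)\}$. The function $P_s$ is smooth in all variables up to $s=0$.
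\item At some point, $M_0$ is finitely nondegenerate and has nonzero Levi form.
\end{enumerate}
\end{Pro}

\begin{proof}
If $M$ has a nondegenerate model, take $\Phi=(s^{m\mu_j}\xi_j)_j$ for a common denominator $m$ of the weights, and $h=\mathrm{id}$. So assume that $M$ has type at most $N\in\mathbb N$. In suitable coordinates it is given by
\begin{equation}\label{Ntrunc}
\Im w=\psi(z,\bar z)+O(|z|^{N+1}+|z||\Re w|+|\Re w|^2),
\end{equation}
where $\psi$ is a polynomial of degree at most $N$ without pluriharmonic terms.

\emph{Step 1: admissible weights.} Let $e=(e_1,\dots,e_r)$ be a basis of the polynomials in $z$ of degree at most $N$ that vanish at $0$. Write $\psi=\sum c_{ij}e_i\bar e_j$. Let $I_e\subset\C[x_0,\dots,x_r]$ be the homogeneous ideal of the closure of $\{[1:e(z)]\}$. For $a\in\R^r$ give $x_i$ weight $a_i$ and $x_0$ weight $0$. Let $\ini_aI_e$ be the ideal of forms of lowest weight. Call $(e,a)$ \emph{admissible} if
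\begin{itemize}
\item $0<a_1\le\dots\le a_r$, and $c_{ij}=0$ whenever $a_i+a_j<1$;
\item $\ini_aI_e$ is contained in a prime ideal containing no nonzero linear form.
\end{itemize}
This prime may be taken to be a minimal prime $\mathfrak p$ of $\ini_aI_e$. The monomial basis, with $a_i=\deg e_i$, is admissible.

Let $(e,a)$ be admissible, with $a$ rational and with common denominator $m$. The closure of $\{(t,(t^{-ma_i}e_i(z))_i):t\ne0\}$ in $\C\times\C^r$ is irreducible of dimension $n+1$. Its fibre over $t=0$ is $V(\ini_aI_e)\cap\{x_0=1\}$ \cite[Thm.~15.17]{Ei}. So $\mathcal Z=V(\mathfrak p)\cap\{x_0=1\}$ is a component of this fibre, of dimension $n$.

Normalize the total space and take a generic point of a divisor over $\mathcal Z$. There we have local coordinates $(s,\xi)$, where $t=s^l$ and $\xi$ consists of $n$ of the coordinates of $\C^r$. Replacing $m$ by $lm$, we obtain holomorphic maps $\Phi$ and $y$ with
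\begin{equation}\label{param}
e_i(\Phi(s,\xi))=s^{ma_i}y_i(s,\xi).
\end{equation}
Here $n$ of the $y_i$ are the $\xi_j$, and $y(0,\cdot)$ parametrizes an open subset of $\mathcal Z$. This gives (1).

For generic $\xi$, the curve $s\mapsto(\Phi(s,\xi),0)$ has order $ma_1$, and $\psi=O(|s|^m)$ along it. By \eqref{Ntrunc}, its order of contact with $M$ is at least $\min(1/a_1,N+1)$. Hence $a_1\ge1/N$. The remainder in \eqref{Ntrunc} is therefore $o(s^m)$ after composition with $\Pi_s$. This gives (2), with
$$P_0=\sum_{a_i+a_j=1}c_{ij}\,y_i(0,\xi)\overline{y_j(0,\xi)} .$$

\emph{Step 2: there is a lexicographically least admissible $a$, and it is rational.} We use two facts about Gr\"obner bases. First, $\ini_b(\ini_aI)=\ini_{a+\eps b}I$ for small $\eps>0$ \cite[\S2.4]{MS}. Second, the degrees in the reduced Gr\"obner bases of $I_e$ are bounded independently of $e$ and of the term order \cite{Du}.

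By the second fact, there is a finite rational hyperplane arrangement on whose relatively open faces $\ini_aI_e$ is constant, for every $e$. Add the hyperplanes $a_i=0$, $a_i=a_j$ and $a_i+a_j=1$. The set $\Sigma$ of admissible weights is then a union of faces. By Step 1, $a_1\ge1/N$ on $\Sigma$.

It suffices to show that $\Sigma$ is closed. Let $(e,a')$ be admissible, and let $a$ lie in the closure of the face of $a'$. The first condition passes to the limit. Moreover $\ini_{a'}I_e=\ini_b(\ini_aI_e)$ with $b=a'-a$. Some product of minimal primes of $\ini_aI_e$ lies in $\ini_aI_e$. Hence any prime containing $\ini_{a'}I_e$ contains $\ini_b\mathfrak p$ for one of these primes $\mathfrak p$. If the former contains no linear form, neither does $\mathfrak p$. So $(e,a)$ is admissible.

\emph{Step 3: the least $a$ satisfies} (3). Let $\mathcal L$ now be the span of the linear forms $\sum_{i:\,a_i+a_j=1}c_{ij}x_i$, for $1\le j\le r$. It is a graded space. Let $K\subset\C(\mathcal Z)$ be the field that it generates. We claim that $\C(\mathcal Z)$ is algebraic over $K$.

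If not, let $k$ be the least index with $x_k$ transcendental over $K$. Choose a real valuation $v$ of $\C(\mathcal Z)$ that is trivial on $K$ and has $v(x_k)<0$. Change the basis within each space of fixed weight so that two conditions hold. First, $\mathcal L$ is spanned by some of the $x_i$. Second, the $v$-initial forms of the $x_i$ of each fixed weight are linearly independent. This is possible because two filtrations of a vector space have a common adapted basis, and it preserves admissibility.

Put $b_i=v(x_i)$ and $a'=a+\eps b$. Then $b_i=0$ if $a_i<a_k$ or $x_i\in\mathcal L$, and $b_i<0$ for some $i$ with $a_i=a_k$. So, after reordering, $a'$ is lexicographically smaller than $a$. If $c_{ij}\ne0$, then either $a_i+a_j>1$ or $x_i,x_j\in\mathcal L$. In both cases $a_i'+a_j'\ge1$ for small $\eps$.

Consider the homomorphism to the graded ring of $v$ that sends $x_0$ to $1$ and each other $x_i$ to its initial form. Its kernel is prime and contains $\ini_b\mathfrak p\supset\ini_{a'}I_e$. So it contains a minimal prime $\mathfrak p'$ of $\ini_b\mathfrak p$, which is homogeneous for both $a$ and $b$. If $\mathfrak p'$ contained a linear form, it would contain a bihomogeneous one, and this is excluded by the choice of basis. Thus $a'$ is admissible, which contradicts minimality and proves the claim.

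We have $P_0=\sum\pm|\ell_k|^2$ for a basis $(\ell_k)$ of $\mathcal L$. The functions $1,\ell_k$ are linearly independent on $\mathcal Z$. Hence the vectors $\d_{\bar\xi}^\alpha\d_\xi P_0$, $|\alpha|\ge1$, span the same space as the $d\ell_k$. By the claim, this space is $\C^n$ at a generic point. This proves (3).
\end{proof}

The next lemma is a uniform linear version of the complete systems of Han \cite{Ha} and Ebenfelt \cite{E}. We use $\eta=(\xi,\Re\omega)$ as coordinates on $M_s$.

\begin{Lem}\label{sys}
Suppose that $M_0$ is $l$-nondegenerate at $\eta_0$ and has nonzero Levi form there. Let $u=u_s:M_s\to\C^{n+1}$ be CR maps, defined on a fixed neighbourhood of $\eta_0$. Assume that $u_s\to0$ in $C^\infty$ as $s\to0$, and that $\mathrm{id}+u_s$ takes values in $M_s$. Then, near $\eta_0$ and for small $s$,
$$|j^{2l+1}u_s(\eta)|\le C\,|j^{2l}u_s(\eta)|,$$
with $C$ independent of $s$.
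\end{Lem}

\begin{proof}
Choose a frame $L_1,\dots,L_n$ of $T^{1,0}M_s$ and a real transversal field $T$, smooth in $s$. Arrange that $[\bar L_1,L_1]\equiv\lambda T$ with $\lambda\ne0$, and $[\bar L_1,L_i]\equiv0$ for $i>1$, modulo the complex tangent bundle.

Let $\mathcal D_j(u)$ be the set of linear combinations of derivatives of order at most $j$ of the components of $u$, with coefficients bounded in $C^\infty$ as $s\to0$. Since $\bar L_iu=0$, the set $\mathcal D_j(u)$ is stable under the $\bar L_i$. Likewise $\mathcal D_j(\bar u)$ is stable under the $L_i$.

Put $\rho_s=P_s-\Im\omega$ and $Z=(\xi,\omega)$. On $M_s$ we have
$$0=\rho_s(Z+u)-\rho_s(Z)=A\cdot u+\bar A\cdot\bar u,\qquad A=\int_0^1\d_Z\rho_s(Z+\theta u)\,d\theta .$$
As $s\to0$, $A\to\d_Z\rho_0$ in $C^\infty$. So the vectors $\bar L^\alpha A$, $|\alpha|\le l$, span $\C^{n+1}$, uniformly in $s$. Applying $\bar L^\alpha$ to the identity gives $u\in\mathcal D_l(\bar u)$. Hence $L^\beta u\in\mathcal D_l(\bar u)$ for all $\beta$. By conjugation, $\bar u\in\mathcal D_l(u)$, so $L^\beta u\in\mathcal D_{2l}(u)$.

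We show by induction on $j$ that $T^jL^\beta u\in\mathcal D_{2l}(u)$ whenever $j+|\beta|=2l+1$. Assume this up to $j$, and let $j+1+|\beta|=2l+1$. Then $\bar L_1T^jL_1L^\beta u\in\mathcal D_{2l}(u)$. Commute $\bar L_1$ to the right. The result is $(\beta_1+1)\lambda T^{j+1}L^\beta u$, modulo $\mathcal D_{2l}(u)$ and derivatives of order $2l+1$ with at most $j$ factors $T$. This completes the induction. Derivatives of order $2l+1$ that contain some $\bar L_i$ reduce to lower order, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $F$ be the automorphism. In the notation of Proposition \ref{scale}, put
$$H(z,w)=(h(z),w),\qquad\delta_s(\xi,\omega)=(s^{k_1}\xi_1,\dots,s^{k_n}\xi_n,s^m\omega),$$
so that $H\circ\Pi_s=\delta_s$. Define CR maps on $M_s$ by
$$u_s=\delta_s^{-1}\circ(H\circ F-H)\circ\Pi_s .$$
By flatness, $u_s$ and all its derivatives are $O(s^K)$ for every $K$. At the point $\Pi_s(\xi,\omega)$, the inverse of $dH$ is $O(s^{-K_0})$ for some $K_0$. So $H$ is injective on a ball of radius $cs^{K_0}$ about this point. It follows that $F\circ\Pi_s=\Pi_s\circ(\mathrm{id}+u_s)$ for small $s$, and Lemma \ref{sys} applies.

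Local injectivity of $H$ also gives $\Pi_{\lambda s}=\Pi_s\circ\delta_\lambda$ for $\lambda$ near $1$. Hence $u_{\lambda s}(\eta)=\delta_\lambda^{-1}u_s(\delta_\lambda\eta)$. Differentiating at $\lambda=1$ expresses $s\d_su_s$ as a fixed first order linear differential operator in $\eta$ applied to $u_s$. By Lemma \ref{sys}, the function $J(s)=|j^{2l}u_s(\eta)|^2$ therefore satisfies
$$|sJ'(s)|\le CJ(s).$$
Thus $J(s_1)\le(s_1/s)^CJ(s)$ for $0<s<s_1$, with $s_1$ small. Letting $s\to0$ gives $J\equiv0$.

So $F$ is the identity on nonempty open subsets of $M$ arbitrarily close to $0$. The hypersurface is minimal at all points near $0$, so CR functions extend locally to one side \cite{Tr}. A CR function that vanishes on an open subset of a small connected neighbourhood of $0$ in $M$ therefore vanishes on all of it. Hence $F=\mathrm{id}$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
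Let $F\ne\mathrm{id}$ be tangent to the identity. By Theorem \ref{flat}, the logarithm $X$ of its Taylor series is a nonzero nilpotent symmetry. By Proposition \ref{main}, in normal coordinates the quadratic part of $G$ is a nonzero multiple of $w^2$. The quadratic part of $F$ transforms as a tensor, and the coordinate change preserves the complex tangent space $\{w=0\}$. So $G_{ww}(0)\ne0$ in the original coordinates. This proves Theorem \ref{T1}; for the last assertion, apply it to $F_2^{-1}\circ F_1$.

By Proposition \ref{bal}, $M$ is formally equivalent to a balanced model. If $M$ is real-analytic, the equivalence converges. Indeed, formal equivalences between essentially finite, minimal real-analytic hypersurfaces are convergent \cite{BER00}. Conversely, on a balanced model the flow of $X_1$ consists of automorphisms tangent to the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
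Compact real-analytic hypersurfaces are of finite type \cite{DF,DA}. Automorphisms of $\Omega$ extend to diffeomorphisms of $\overline\Omega$ \cite{BL,C87}. So Theorem \ref{T1} gives $F=\mathrm{id}$ on an open part of $\d\Omega$, and hence on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Nonpositive weights.} Symmetries of negative weight are rigid. So $\g_{-1}=\R W$, and by Lemma \ref{liou} the other negative weights are of the form $-1/m$ with $m$ even. For $X\in\g_0$ we have $[W,X]=aW$ with $a\in\R$, and $X-aE$ is rigid. So $\g_0=\R E\oplus\mathfrak k$, and Lemma \ref{rot} applies.

Let $z'$ be the $\kappa$ variables of weight $\frac12$, and let $z''$ be the others. Write
$$P=Q(z',\bar z')+2\Re\sum z'_jA_j(z'',\bar z'')+P''(z'',\bar z''),$$
with $Q$ Hermitian and semipositive. The Levi form in the directions $z''$ is affine in $z'$ and semipositive, so each $A_j$ is pluriharmonic. It is antiholomorphic because $P$ has no pluriharmonic terms. A null vector $v$ of $Q$ would give $\sum v_jA_j=0$ by plurisubharmonicity, and then $v\cdot\d_{z'}P=0$. So $Q>0$. After completing the square we may assume that $P=|z'|^2+P'(z'',\bar z'')$.

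Hence $\g_{-1/2}$ consists of the fields
$$T_v=v\cdot\d_{z'}+2i\,\bar v\cdot z'\,\d_w,\qquad v\in\C^\kappa,$$
and $[T_v,T_{iv}]=4|v|^2W$.

\emph{Positive weights.} Let $X\ne0$ be homogeneous of positive weight. If $f_w(0)=0$, then $X$ is nilpotent. By Proposition \ref{nilmodel}, $P$ is then balanced and $X\in\R X_1$. If $f_w(0)\ne0$, then $[W,X]$ is nonzero of some weight $-\mu_j$, and Lemma \ref{int} gives $X\in\g_{1/2}$. So the only possible positive weights are $\frac12$ and $1$, and $\g_1\ne0$ exactly when $P$ is balanced.

The map $\operatorname{ad}W:\g_{1/2}\to\g_{-1/2}$ is injective by Lemma \ref{liou}. It commutes with the action of $U(\kappa)$ on $z'$, and this action is irreducible over $\R$. If $\g_{1/2}\ne0$, the map is therefore onto. Preimages $X,X'$ of $T_v,T_{iv}$, with $v\neq0$, then satisfy
$$[W,[W,[X,X']]]=2[T_v,T_{iv}]\ne0 .$$
So $\g_1\ne0$ and $P$ is balanced. This settles the case when $P$ is not balanced.

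If $P$ is balanced, then $[W,X_1]=2E$. For $T\in\g_{-1/m}$, $m\ge2$, we get $[W,[T,X_1]]=\frac2mT$. So $T\ne0$ forces $\g_{1-1/m}\ne0$, that is, $m=2$. The same identity shows that $\dim\g_{1/2}=2\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The model is a limit of weighted dilates of $M$, so it is pseudoconvex. Let $F\ne\mathrm{id}$ be tangent to the identity. By Theorem \ref{flat}, $\log F\ne0$. Its component of lowest weight is a symmetry of $M_P$ that vanishes to second order. By Proposition \ref{nilmodel}, $P$ is balanced and this component is a nonzero multiple of $X_1$. Hence $G_{ww}(0)\ne0$.
\end{proof}

\begin{Exa}\label{Ex}
The hypersurfaces $\Im w=\Re(z_1\bar z_2^k)$ show that there is no uniform jet order in general \cite{KMZ}. Pseudoconvexity does not restore one. For $k\ge1$ let
$$\Im w=|z_1|^2+r^2,\qquad r=\Im(z_2\bar z_1^k).$$
The maps $(z_1,z_2+\sigma z_1^k,w)$, $\sigma\in\R$, are automorphisms that agree with the identity to order $k-1$.

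For $\xi\in\C^2$ put $\zeta=2i\,\d r(\xi)=\bar z_1^k\xi_2-kz_1^{k-1}\bar z_2\xi_1$. The Levi form of the right side of the equation is
$$|\xi_1|^2+\tfrac12|\zeta|^2+2r\,\Im(k\bar z_1^{k-1}\xi_2\bar\xi_1).$$
Since $|r\xi_2|\le|z_2|\,(|\zeta|+k|z_1|^{k-1}|z_2||\xi_1|)$, the last term is $O(|z_2|)(|\xi_1|^2+|\zeta|^2)$. So the hypersurface is pseudoconvex near $0$, and strictly so where $z_1\ne0$. It is therefore minimal and holomorphically nondegenerate. It contains the $z_2$-axis, in agreement with Theorem \ref{T1}.
\end{Exa}

\end{document}
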